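\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\spe}{sp}
\newcommand{\oo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{On the perfectoidness of local Shimura varieties at infinite level}
\author{Claude}
\date{Autonomous unpublished manuscript}
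\maketitle

\section{Introduction}
We prove that every local Shimura variety becomes a perfectoid space at infinite level. No assumption is made on the group, the $\sigma$-conjugacy class or the prime $p$. The proof goes through affine Deligne-Lusztig varieties, and it uses Kottwitz's Hodge-Newton decomposition \cite{Kot} for the ordinary class.

Fix a $p$-adic field $F$, with valuation ring $\oo$, uniformizer $\pi$, ramification index $e$ and residue field $\mathbf F_q$, where $q=p^f$. Put $k=\overline{\mathbf F}_q$ and $L=W(k)\otimes_{W(\mathbf F_q)}F$, with Frobenius $\sigma$. Let $C$ be a complete algebraically closed extension of $L$, and let $C^\flat$ be its tilt. Our test objects are perfectoid spaces $S$ over $C^\flat$, and $X_S$ is the Fargues-Fontaine curve attached to $F$ and $S$. A closed point of $X_{C^\flat}$ defines a Cartier divisor on every $X_S$.

Let $G$ be a connected reductive group over $F$. An element $b\in G(L)$ gives a $G$-bundle $\cE_b$ on $X_S$. Choose distinct closed points $\infty_1,\dots,\infty_n$ of $X_{C^\flat}$ and, for each $i$, a conjugacy class $\mu_i$ of cocharacters of $G$ over the residue field of $\infty_i$. Define
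\begin{equation}\label{sht}
\Sht(S):=\{\text{modifications } \cE_1\dashrightarrow\cE_b \text{ on $X_S$, of type $\mu_i$ at $\infty_i$ for all $i$}\}.
\end{equation}
Type $\mu_i$ means that the modification lies in the double coset of $\mu_i(\xi)^{-1}$, where $\xi$ is a local equation for $\infty_i$. A cocharacter is called minuscule if its pairings with the roots lie in $\{0,\pm1\}$.

Suppose that $n=1$, that $\infty_1$ is the point given by $C$, and that $\mu=\mu_1$ is minuscule. Then $\Sht$ is the inverse limit $\mathcal M_\infty$, formed in diamonds, of the tower of rigid spaces $\mathcal M_K$ over $C$ which is the local Shimura variety of $(G,b,\mu)$; see \cite{RV} and \cite[Lectures 23, 24]{SW20}. For hyperspecial $K$ the reduction of $\mathcal M_K$ is the affine Deligne-Lusztig variety $X^G_\mu(b)$.

\begin{thm}\label{main}
Assume that every $\mu_i$ is minuscule and that $n\le[F:\mathbf Q_p]$. Then $\Sht$ is representable by a perfectoid space. In particular, for every local Shimura datum $(G,b,\mu)$, the diamond $\mathcal M_\infty$ is a perfectoid space over $C$.
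\end{thm}

\begin{cor}\label{vanishing}
Let $U$ be a quasi-compact open subset of $\mathcal M_\infty$. Then $H^i_v(U,\cO^+)$ and $H^i_v(U,\cO^+/p)$ are almost zero for $i>\dim\mathcal M_K$.
\end{cor}

The theorem is proved for split groups in \S\ref{sec5}, and the general case is deduced in \S\ref{sec6}. A translate of any given point of $\Sht$ lies in an open subset which is pro-\'etale over a space $\Ch$ of chains of lattices in characteristic $p$. The space $\Ch$ is a family of perfectoid balls along an affine Deligne-Lusztig variety (\S\S\ref{sec2}, \ref{sec3}). The difficulty is that a point of $\Ch$ determines the center of its ball only up to a topologically nilpotent error. In \S\ref{sec4} we show that the centers can locally be chosen in a canonical way. It follows that $\Sht$ is locally a retract of a perfectoid space. No formal model of $\mathcal M_K$ is used.

The earlier results are as follows. Theorem \ref{main} is due to Weinstein \cite{Wei} for the Lubin-Tate tower and to Scholze-Weinstein \cite{SW13} for Rapoport-Zink spaces. Their method extends to data of Hodge type, and Shen \cite{Shen} treated unramified data of abelian type. For the global counterparts see \cite{Sch15,HJ}. All of this work rests on $p$-divisible groups or abelian varieties. Outside that range, T.~He \cite{He} has used Sen theory to prove that Shimura varieties of infinite level are perfectoid point by point, a statement which does not produce perfectoid neighborhoods. As far as we know, Theorem \ref{main} is new for data that are not of abelian type, including those of types $E_6$ and $E_7$.

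Several ideas are borrowed. Moving a point toward the ordinary locus is the strategy of \cite{Sch15}. Lemma \ref{igusa} is a special case of a theorem of Gleason-Ivanov-Zillinger \cite{GIZ}, for which we give a direct proof. The specialization map is Gleason's \cite{Gle}. Proposition \ref{nf} is a version, for chains, of the deformation theory of shtukas and displays in \cite{HV,BP,Ito}, and Lemma \ref{dwork} is Dwork's trick. The new ingredients are the estimates of Lemmas \ref{contract} and \ref{estimates} and the argument of \S\ref{sec4}.

\section{Normal forms}\label{sec2}
\subsection{Notation}
Until the end of \S\ref{sec5} the group $G$ is split and the hypotheses of Theorem \ref{main} are in force. Thus $n\le ef$. We extend $G$ to a reductive group over $\oo$, fix a split maximal torus and a Borel subgroup containing it, and take the $\mu_i$ to be dominant. We also fix a closed embedding $G\subset SL_m$ over $\oo$ in which the torus is diagonal. For an ideal $\fa$ of a ring $A$, the kernel of $G(A)\to G(A/\fa)$ is denoted by $G(\fa)$.

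Put $d_i=\mu_i(\pi)$. Let $P_i$ be the parabolic subgroup on whose Lie algebra $\mu_i$ has non-negative weights, let $\bar P_i$ be the opposite one, and let $N_i$, $\bar N_i$ be their unipotent radicals. The root subgroups give an isomorphism $u_i:\mathbf G_a^{m_i}\to\bar N_i$, and $d_iu_i(x)d_i^{-1}=u_i(x/\pi)$.

Let $\Lambda$ be a flat $\oo$-algebra with $\pi$ in its Jacobson radical. For $y\in G(\Lambda)$ we have
\begin{equation}\label{parab}
d_iyd_i^{-1}\in G(\Lambda)\iff y\in P_i \bmod\pi,\qquad
d_i^{-1}yd_i\in G(\Lambda)\iff y\in\bar P_i\bmod\pi.
\end{equation}
The implications $\Rightarrow$ are seen on matrix entries. The implications $\Leftarrow$ are seen in the big cell, since $\mu_i$ is minuscule.

Fix a pseudo-uniformizer $\varpi$ of $C^\flat$. The letter $s$ always stands for $\varpi^\delta$ with $0<\delta\in\mathbf Z[1/p]$. For a perfect $k$-algebra $R$ put $W_\oo(R)=W(R)\otimes_{W(\mathbf F_q)}\oo$, and write $\varphi$ for its $q$-Frobenius. In this section $(R,R^+)$ is an affinoid perfectoid algebra over $C^\flat$, and $A=W_\oo(R^+)$. The ring $A$ is $[s]$-adically complete, and $A/[s]$ has no $\pi$-torsion.

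\subsection{Some ideals in $A$}
Let $c\in R^{\circ\circ}$ and $c'\in R^+$. Consider the set of Witt vectors $(X_0,X_1,\dots)\in W(R^+)$ such that
\[
X_j\in(c,\,s^{p^j}c')\quad\text{for all }j.
\]
This is an ideal, because the $j$-th Witt polynomials for sum and product are homogeneous of weight $p^j$. We write $\fa(c,c')$ for the direct sum of its multiples by $1,\pi,\dots,\pi^{e-1}$, which is an ideal of $A$. For example, $\fa(0,1)=[s]A$.

\begin{lem}\label{ideals}
\begin{enumerate}
\item $\varphi(\fa(c,c'))\subset\fa(c^q,s^{q-1}c'^q)$.
\item $(\fa(c^p,c'^p):p)=\fa(c,c')$.
\item Let $\fb=(\fa(c,c'):\pi^i)$ with $i\ge0$. If $t,t'\in sR^+$ and $t-t'$ lies in the image of $\fb$ in $R^+=A/\pi$, then $[t]-[t']\in\fb$.
\end{enumerate}
\end{lem}
\begin{proof}
The first part is clear. The second follows from the formula $p(X_0,X_1,\dots)=(0,X_0^p,X_1^p,\dots)$, since $R^+$ is perfect.

For the third, part (2) lets us assume that $i<e$. Reducing to $A/p=R^+[\pi]/\pi^e$, we see that the image of $\fb$ in $R^+$ is $(c,sc')$. The $j$-th Witt coordinate of $[t]-[t']$ is the product of $t-t'$ and a form of degree $p^j-1$ in $t,t'$. It therefore lies in $(c,s^{p^j}c')$, so that $[t]-[t']\in\fa(c,c')\subset\fb$.
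\end{proof}

\subsection{A contraction lemma}
The bound on $n$ is used only in the next lemma. One application of $\varphi$ pays for $ef$ divisions by $\pi$, with a little left over.

\begin{lem}\label{contract}
Let $h_0,\dots,h_n$ and $k_i,k_i'$ be elements of $G(A)$, and let $t_i,t_i'\in(sR^+)^{m_i}$. Suppose that
\[
h_{i-1}^{-1}\cdot d_iu_i([t_i])k_i\cdot h_i=d_iu_i([t'_i])k'_i\qquad(1\le i\le n),
\]
that $k_i\equiv k_i'$ modulo $\fa(c^q,0)$, and that $h_n\in\varphi(G(\fa(c,c')))$. Then for all $i$ we have
\[
h_i\in G(\fa(c,s^{1-1/q}c')),\qquad t_i\equiv t_i'\bmod(c,sc').
\]
\end{lem}
\begin{proof}
Put $\fb_j=(\fa(c^q,s^{q-1}c'^q):\pi^j)$. These ideals lie in the Jacobson radical of $A$. For $j\le n\le ef$, Lemma \ref{ideals}(2) gives $\fb_j\subset\fb_{ef}=\fa(c,s^{1-1/q}c')$.

We show by descending induction that $h_i\in G(\fb_{n-i})$. For $i=n$ this is Lemma \ref{ideals}(1). Assume it for some $i\ge1$, and write the $i$-th equation as
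\begin{equation}\label{step}
d_i^{-1}h_{i-1}d_i=u_i([t_i])\cdot k_ih_ik_i'^{-1}\cdot u_i(-[t_i']).
\end{equation}
The middle factor lies in $G(\fb_{n-i})$. By \eqref{parab} the right side lies in $P_i$ modulo $\pi$. Since $P_i\cap\bar N_i$ is trivial, $t_i-t_i'$ lies in the image of $\fb_{n-i}$. This gives the congruence claimed for $t_i$.

By Lemma \ref{ideals}(3) the right side of \eqref{step} now lies in $G(\fb_{n-i})$. Write it as $u_i(x)a$ with $a\in P_i(\fb_{n-i})$, where the coordinates of $x$ lie in $\fb_{n-i}\cap\pi A$. Then $h_{i-1}=u_i(x/\pi)\,d_iad_i^{-1}$ lies in $G(\fb_{n-i+1})$.
\end{proof}

\begin{prop}\label{nf}
Let $k_i\in G(A)$ and $\beta_i\in G(A)d_iG(A)$, with $\beta_i\equiv d_ik_i$ modulo $[s]A[1/\pi]$. Then there are $h_0,\dots,h_n\in G([s]A)$ with $h_n=\varphi(h_0)$, and $t_i\in(sR^+)^{m_i}$, such that
\[
h_{i-1}^{-1}\beta_ih_i=d_iu_i([t_i])k_i\qquad(1\le i\le n).
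\]
\end{prop}
\begin{proof}
Write $\beta_i=ad_ia'$ with $a,a'\in G(A)$. The element $d_i^{-1}ad_i$ is integral over $A/[s]$, so $a$ lies in $\bar P_i$ modulo $(\pi,[s])$ by \eqref{parab}. Hence $a=a_1a_2$, where $a_1\in N_i([s]A)$ and $a_2$ lies in $\bar P_i$ modulo $\pi$. Using \eqref{parab} again, we get $\beta_i\in a_1d_iG(A)$. After a first change of basis, with $h_{i-1}=a_1$, we may therefore assume that $\beta_i=d_ik_i'$ with $k_i'\equiv k_i$ modulo $[s]$.

Given $\eta\in G([s]A)$, put $h_n=\varphi(\eta)$ and define $h_{n-1},\dots,h_0$ as follows. Write
\[
k_i'h_ik_i^{-1}=a\,u_i(x),\qquad a\in P_i([s]A),\quad x\in([s]A)^{m_i}.
\]
Let $t_i$ be the reduction of $x$ modulo $\pi$, and put $h_{i-1}=d_i\,a\,u_i(x-[t_i])\,d_i^{-1}$. This element lies in $G([s]A)$, and the required equations hold. Put $\Theta(\eta)=h_0$. It remains to find a fixed point of $\Theta$.

If $\eta$ and $\tilde\eta$ give $h_i$ and $\tilde h_i$, then Lemma \ref{contract} applies to the elements $\tilde h_i^{-1}h_i$, with $c=0$. Thus $\eta\equiv\tilde\eta$ modulo $\fa(0,c')$ implies $h_i\equiv\tilde h_i$ modulo $\fa(0,s^{1-1/q}c')$ and $t_i\equiv\tilde t_i$ modulo $sc'$. So the sequence $\Theta^j(1)$ and the associated $h_i$, $t_i$ converge in every Witt coordinate. The limits solve our problem.
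\end{proof}

\section{Chains of lattices}\label{sec3}
\subsection{Notation}
Let $S=\Spa(R,R^+)$ and $A=W_\oo(R^+)$. For an interval $I\subset[0,\infty]$, let $\cY_I$ be the part of $\Spa A\setminus\{\pi=[\varpi]=0\}$ where $\log|[\varpi]|/\log|\pi|$ lies in $I$, and let $B_I$ be its ring of functions. We put $\cY=\cY_{(0,\infty)}$, so that $X_S=\cY/\varphi^{\mathbf Z}$. For $a=1$ and $a=q$ the sequence
\begin{equation}\label{mv}
0\to A[1/\pi]\to B_{[0,a]}[1/\pi]\oplus B_{[1,\infty]}\to B_{[1,a]}\to0
\end{equation}
is exact \cite[\S II.2]{FS}. In particular $B_{[0,\infty]}=A$. The ring $A^\dagger=\varinjlim_{r\to0}B_{[0,r]}$ is henselian along $\pi$, with $\pi$-adic completion $W_\oo(R)$; see \cite{KL}.

The ring $B_{(0,\infty]}$ maps to $A\langle[s]/\pi\rangle[1/\pi]$, and from there to $(A/[s])[1/\pi]$. We call this \emph{reduction modulo $[s]$}. The kernel $\mathfrak k_s$ of the second map is generated by $[s]/\pi$, and
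\begin{equation}\label{nilp}
\varphi^j\bigl(([s]/\pi)A\langle[s]/\pi\rangle\bigr)\subset\pi^{q^j-1}([s]/\pi)A\langle[s]/\pi\rangle.
\end{equation}

A \emph{product of points} is an affinoid perfectoid space for which $R^+=\prod C_j^+$, where the $(C_j,C_j^+)$ are algebraically closed affinoid fields. Such spaces are strictly totally disconnected, and every quasi-compact diamond over $C^\flat$ has a v-cover by one. We write $\Gr$ for the Witt vector affine Grassmannian of $G$ over $k$. It is an increasing union of perfections of projective varieties \cite{Zhu,BS}.

\subsection{Chains and framed chains}
A \emph{lattice} over $S$ is a $G$-torsor $\cP$ on $\cY_{[0,\infty)}$ with a trivialization over $\cY$. A basis of $\cP$ near $\pi=0$ is thus an element of $G(B_{(0,r]})$. A \emph{chain} is a sequence of lattices $\cP_0,\dots,\cP_n$ such that $\cP_n=b\varphi(\cP_0)$ and such that, \'etale locally on $S$, there are bases $g_i$ of the $\cP_i$ near $\pi=0$ with $g_{i-1}^{-1}g_i\in G(A^\dagger)d_iG(A^\dagger)$. Chains form a v-sheaf $\Ch$, by \cite[Proposition 19.5.3]{SW20}.

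A \emph{framed chain} over $R^+$ is a sequence $g_0,\dots,g_n\in G(B_{(0,\infty]})$ such that
\[
g_n=b\varphi(g_0),\qquad \beta_i:=g_{i-1}^{-1}g_i\in G(A)d_iG(A).
\]
It defines a chain. Since $B_{[0,\infty]}=A$, two framed chains define the same chain if and only if $g_i'=g_ih_i$ for some $h_i\in G(A)$. In that case $h_n=\varphi(h_0)$.

\begin{lem}\label{dwork}
Let $(g_i)$ be a framed chain, and let $\beta_i'\in G(A)d_iG(A)$ be congruent to $\beta_i$ modulo $[s]$. There is a unique framed chain $(g_i')$ with $g_{i-1}'^{-1}g_i'=\beta_i'$ and $g_i'\equiv g_i$ modulo $[s]$.
\end{lem}
\begin{proof}
We need a fixed point, congruent to $g_0$, of the additive operator $\psi(g)=b\varphi(g)(\beta_1'\cdots\beta_n')^{-1}$. The matrix $\psi(g_0)-g_0$ has entries in $\mathfrak k_s$, and by \eqref{nilp} the operator $\psi$ is topologically nilpotent on such matrices. So $g_0'=\lim\psi^j(g_0)$ is the unique solution in $G(A\langle[s]/\pi\rangle[1/\pi])$. The equation $g_0'=\psi(g_0')$ extends it to $\cY_{(0,\infty]}$.
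\end{proof}

\begin{lem}\label{anschutz}
Over a product of points every chain comes from a framed chain.
\end{lem}
\begin{proof}
We use the theorem of Kedlaya and Ansch\"utz that over a product of points every $G$-torsor on $\cY_{[0,\infty]}$ is trivial; see \cite{Ked}, \cite[\S11]{Ans} and \cite[\S2]{Gle}. Extend $\cP_i$ to $\cY_{[0,\infty]}$ by the trivial torsor. Choose bases $g_0,\dots,g_{n-1}$, and put $g_n=b\varphi(g_0)$.

The $\beta_i$ are meromorphic along $\pi=0$, so they lie in $G(A[1/\pi])$. The resulting $R^+$-point of $\Gr$ lies in the closed orbit $G/\bar P_i$, because this is so over $R$. It lifts to $G(R^+)$, since $R^+$ is a product of local rings. Therefore $\beta_i\in G(A)d_iG(A)$.
\end{proof}

Let $\xi$ be a chain over a product of points. Reducing $g_0,\dots,g_{n-1}$ to $W_\oo(R^+/R^{\circ\circ})[1/\pi]$, we get a point
\[
\spe(\xi)\in\Gr^n(R^+/R^{\circ\circ}).
\]
It is independent of the framing and functorial in $S$. It lies in the closed subscheme $Z\subset\Gr^n$ defined by the conditions $g_{i-1}^{-1}g_i\in G/\bar P_i$, where $g_n=b\varphi(g_0)$. For $n=1$ this subscheme is $X^G_\mu(b)$.

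\subsection{Charts}
A \emph{chart} consists of a domain $E=k[a_1,\dots,a_N]$, with perfection $E_\infty$, and elements $g_0,\dots,g_{n-1}$ of $G(W_\oo(E_\infty)[1/\pi])$, subject to three conditions.
\begin{enumerate}
\item The entries of the $g_i$ are polynomials over $L$ in $[a_1],\dots,[a_N]$.
\item With $g_n=b\varphi(g_0)$, the elements $k_i:=d_i^{-1}g_{i-1}^{-1}g_i$ lie in $G(W_\oo(E_\infty))$.
\item For some non-zero $\theta\in E$, the resulting map $\Spec E_\infty\to Z$ is injective on geometric points where $\theta\ne0$.
\end{enumerate}

\begin{lem}\label{charts}
Let $\eta$ be a point of $Z$ with residue field $K$, and let $\cV$ be a valuation ring of $K$ containing $k$. There is a chart with $E\subset\cV$ such that $K$ is the fraction field of $E_\infty$ and $\Spec K\to\Spec E_\infty\to Z$ is the point $\eta$.
\end{lem}
\begin{proof}
Each of the $n$ components of $\eta$ lies in an Iwahori orbit of $\Gr$. That orbit is an open subset of a Demazure variety mapping to $\Gr$, which is an iterated perfect $\mathbf P^1$-bundle \cite[\S1.4]{Zhu}. By properness our $K$-point extends to a $\cV$-point of the Demazure variety. Now $\mathbf P^1(\cV)$ is the union of two copies of $\mathbf A^1(\cV)$. So the component is represented by a finite product $g_i$ of elements of $G(L)$ and root elements $u_\alpha(\pi^j[a])$ with $a\in\cV$.

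The $\cV$-point $g_{i-1}^{-1}g_i$ of $G/\bar P_i$ lies in a Weyl translate of the big cell. Multiplying $g_{i-1}$ on the right by a Weyl group representative and by elements $u_\alpha([a])$ with $a\in\cV$, we make it the base point. Then $k_i\in G(W_\oo(\cV))$.

Let $E$ be generated by all the elements $a$ used so far, together with finitely many elements of $\cV$ that generate $K$ as a perfect field. Conditions (1) and (2) hold. Condition (3) holds because $\Spec E_\infty$ is birational to the closure of $\eta$.
\end{proof}

Fix a chart. Let $\cD(S)$ be the set of pairs $(z,t)$, where $z:E\to\cO^+(S)$ is a $k$-algebra homomorphism and $t=(t_i)$ with $t_i\in\cO^{\circ\circ}(S)^{m_i}$. Then $\cD$ is a perfectoid space, namely the perfection of the product of an affinoid and an open ball. Apply Lemma \ref{dwork} to the framed chain $(g_i(z))$ and the elements
\[
\beta_i'=d_iu_i([t_i])k_i(z),
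\]
with any $s$ dividing $t$. This gives a chain $\xi(z,t)$, and hence a map $\cD\to\Ch$.

\subsection{Two estimates}
For points $z,z'$ of $\Spec E$ with values in a valuation ring of rank one, put $|z-z'|=\max_j|a_j(z)-a_j(z')|$.

\begin{lem}\label{estimates}
There are positive constants $\gamma$ and $\Gamma$, depending only on the chart, with the following properties. Let $S=\Spa(C',\cO_{C'})$ be a geometric point, and suppose that $\xi(z,t)=\xi(z',t')$ in $\Ch(S)$.
\begin{enumerate}
\item If $|z-z'|<1$, then $|t-t'|\le|z-z'|^\gamma$.
\item If $|\theta(z)|=|\theta(z')|=1$, then $|z-z'|^\Gamma\le\max(|t|,|t'|)$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $s$ dividing $t$ and $t'$. The two framed chains differ by elements $h_i\in G(A)$. These satisfy the equations of Lemma \ref{contract}, with $k_i=k_i(z)$, $k_i'=k_i(z')$ and $h_n=\varphi(h_0)$. Moreover
\begin{equation}\label{hcong}
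h_i\equiv g_i(z)^{-1}g_i(z')\bmod[s].
\end{equation}

For the first part choose $c_0$ with $|c_0|=|z-z'|$. The elements $[a_j(z)]-[a_j(z')]$ lie in $\fa(c_0,0)$. By condition (1) on charts there is an integer $l$, depending only on the chart, such that the entries of $k_i(z)-k_i(z')$ and of $g_0(z)^{-1}g_0(z')-1$ lie in $p^{-l}\fa(c_0,0)$. Put $c=c_0^{1/qp^l}$. From \eqref{hcong} and Lemma \ref{ideals}(2) we get
\[
k_i(z)\equiv k_i(z')\bmod\fa(c^q,0),\qquad h_0\in G(\fa(c,1)).
\]
Repeated use of Lemma \ref{contract} shows that $t\equiv t'$ modulo $(c,s^j)$ for all $j$. Thus $\gamma=1/qp^l$ works.

For the second part consider the matrices $(g_i\otimes1)^{-1}(1\otimes g_i)$ over $W_\oo(E_\infty\otimes_kE_\infty)[1/\pi]$. Let $y_1,\dots,y_M$ be the Teichm\"uller coefficients of the negative powers of $\pi$ in their entries. These cut out the set of pairs with the same image in $Z$. By condition (3) on charts and the Nullstellensatz, there is $\Gamma$ such that
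\[
\bigl((\theta\otimes\theta)(a_j\otimes1-1\otimes a_j)\bigr)^\Gamma\in(y_1,\dots,y_M)\quad\text{for all }j.
\]
By \eqref{hcong} each $y_j(z,z')$ is divisible by $s$. Hence $|z-z'|^\Gamma\le|s|$, and we let $|s|$ decrease to $\max(|t|,|t'|)$.
\end{proof}

Let $\xi\in\Ch(S)$ and $z:E\to\cO^+(S)$. We say that $z$ is \emph{close} to $\xi$ if, at every geometric point of $S$ of rank one, the reduction of $z$ maps to $\spe(\xi)$.

\begin{prop}\label{coords}
If $z$ is close to $\xi$, then there is a unique $t=t(z,\xi)$ such that $\xi=\xi(z,t)$.
\end{prop}
\begin{proof}
Uniqueness follows from Lemma \ref{estimates}(1) with $z=z'$. By v-descent we may therefore assume that $S$ is a product of points. Let $(g_i')$ be a framed chain for $\xi$.

The ring $R^+/R^{\circ\circ}$ embeds in the product of the residue fields at the points of rank one, and $\Gr$ is separated. So $g_i(z)^{-1}g_i'$ becomes integral over $W_\oo(R^+/R^{\circ\circ})$. Its finitely many polar coefficients modulo $[\varpi]$ are therefore divisible by some $s$, and its reduction modulo $[s]$ lies in $G(A/[s])$. Lifting this reduction to $G(A)$ and changing $g_i'$, we arrange that $g_i'\equiv g_i(z)$ modulo $[s]$.

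Proposition \ref{nf} now provides $h_i$ and $t$. By the uniqueness in Lemma \ref{dwork}, the framed chain $(g_i'h_i)$ is the one defining $\xi(z,t)$.
\end{proof}

\section{Local lifting to a chart}\label{sec4}
\subsection{Statement}
This section is devoted to the following result.

\begin{prop}\label{lifting}
Let $X$ be a locally spatial diamond over $C^\flat$, let $\xi:X\to\Ch$ be a map, and let $y\in|X|$. There are an open neighborhood $V$ of $y$ and a chart such that $\xi|_V$ factors through $\cD\to\Ch$.
\end{prop}

By Proposition \ref{coords} it is enough to find $z:E\to\cO^+(V)$ close to $\xi$. Such a $z$ is easy to find on a v-cover of $V$. The point is to find one that descends.

\subsection{Germs at $y$}
Replacing $X$ by an open subset, we assume it spatial. Choose v-covers $T_0\to X$ and $T_1\to T_0\times_XT_0$ by products of points, and write $p_1,p_2:T_1\to T_0$ for the projections. The letter $T$ stands for $T_0$ or $T_1$. The letter $V$ runs through the quasi-compact open neighborhoods of $y$, and $T_V$ is the preimage of $V$ in $T$. It is affinoid \cite[Lemma 7.6]{Sch17}.

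Put $T_y=\bigcap_VT_V$. Every open subset of $T$ containing $T_y$ contains some $T_V$. The points of $T_y$ of rank one lie over the maximal generization of $y$, and we call them \emph{test points}.

Call $h\in\varinjlim\cO^\circ(T_V)$ \emph{large} if $|h|=1$ at all test points. For any $s$ we then have $|h|\ge|s|$ on some $T_V$. Let $\cG(T)\subset\varinjlim\cO(T_V)$ be obtained from $\varinjlim\cO^\circ(T_V)$ by inverting the large elements, and put $\fm=\varinjlim\cO^{\circ\circ}(T_V)$. Then $\fm$ is an ideal of $\cG(T)$. An element of $\cG(T)$ lies in $\fm$ if and only if it has absolute value $<1$ at all test points. It is a unit if and only if it has absolute value $1$ at all test points. Simple roots of polynomials lift uniquely from $\cG(T)/\fm$ to $\cG(T)$, since Newton's method converges on $T_V$ for small $V$.

Let $\cS_r(T)$ be the direct limit, over all $V$, all large $h$ and all $M$, of the groups
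\[
h^{-1}\,\cO^\circ(T_V)[[(w_1/h)^{1/p^M},\dots,(w_r/h)^{1/p^M}]].
\]
This is a perfect ring. For $F\in\cS_r(T)$ one may translate the variables by elements of $\fm$. One may also substitute for $w_r$ an element of $\cS_{r-1}(T)$ with constant term in $\fm$. At a test point, $F$ has a reduction $\bar F$, which is a series over the residue field.

\subsection{A lemma about invariant power series}
Let $\tilde x\in\cG(T_0)^r$ be such that $\varepsilon:=p_2^*\tilde x-p_1^*\tilde x$ has coordinates in $\fm$. We say that $F\in\cS_r(T_0)$ is \emph{invariant} if
\[
(p_2^*F)(w)=(p_1^*F)(w+\varepsilon).
\]
Any two test points of $T_0$ lie below a test point of $T_1$. Hence each coefficient of an invariant series is either a unit or an element of $\fm$.

\begin{lem}\label{center}
Let $F_1,\dots,F_D$ be invariant series with constant terms in $\fm$. Fix a test point with residue field $\kappa$. Assume that the $\bar F_j$ do not all vanish on any arc, by which we mean a non-zero $r$-tuple of series without constant term in some $\kappa[[u^{1/p^M}]]$. Then there is $c\in\fm^{\oplus r}$ such that $p_1^*(\tilde x+c)=p_2^*(\tilde x+c)$.
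\end{lem}
\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Write $w=(w',w_r)$ and $\varepsilon=(\varepsilon',\varepsilon_r)$. Some $F=F_j$ has $\bar F(0,w_r)\ne0$. Replacing it by a $p$-power, we assume that its exponents are integers. Let $\nu\ge1$ be the order of $\bar F(0,w_r)$. In $F(0,w_r)$ the coefficient of $w_r^\nu$ is a unit, and the earlier ones lie in $\fm$.

We claim that $F=UQ$, where $U\in\cS_r(T_0)$ has unit constant term and $Q\in\cS_{r-1}(T_0)[w_r]$ is monic of degree $\nu$, its lower coefficients having constant terms in $\fm$. Write $hF=\sum f_a(w/h)^a$ with $f_a\in\cO^\circ(T_V)$. The element $h_1=f_{(0,\nu)}$ is large. Substitute
\[
w_r=hh_1v_r,\qquad w'=hh_1^{\nu+1}v'.
\]
For small $V$ the series $hF/h_1^{\nu+1}$ lies in $\cO^\circ(T_V)[[v]]$, its coefficient of $v_r^\nu$ is $1$, and its coefficients of lower powers of $v_r$ are topologically nilpotent. The Weierstrass preparation theorem over the complete ring $\cO^\circ(T_V)[[v']]$ proves the claim. Weierstrass division in the rescaled rings shows that such a $Q$ is unique, also over $T_1$. Translation by $\varepsilon$ preserves the form of the factorization, so $Q$ is invariant.

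It follows that the coefficients of the polynomial $Q(w',\mathsf X-\tilde x_r)$ in $\mathsf X$ are invariant series in $w'$. Modulo $\fm$ and $w'$ this polynomial is $(\mathsf X-\tilde x_r)^\nu$. Write $\nu=p^a\nu'$ with $\nu'$ prime to $p$. The coefficient of $\mathsf X^{\nu-p^a}$ is then congruent to $-\nu'\tilde x_r^{p^a}$. Dividing it by $-\nu'$ and taking the $p^a$-th root, we obtain an invariant series $\chi(w')$ with $\chi(0)\equiv\tilde x_r$ modulo $\fm$.

Put $F_j'(w')=F_j(w',\chi(w')-\tilde x_r)$. These series are invariant, because
\[
p_2^*\chi(w')-p_2^*\tilde x_r+\varepsilon_r=p_1^*\chi(w'+\varepsilon')-p_1^*\tilde x_r.
\]
An arc on which all $\bar F_j'$ vanish would give one on which all $\bar F_j$ vanish. By induction there is $c'\in\fm^{\oplus(r-1)}$ with $p_2^*c'+\varepsilon'=p_1^*c'$. The two pullbacks of $\chi(c')$ are then equal, and we take $c=(c',\chi(c')-\tilde x_r)$.
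\end{proof}

\subsection{Proof of Proposition \ref{lifting}}
\begin{proof}
Represent $y$ by a geometric point $\Spa(C',C'^+)$, and let $\kappa'$ be the residue field of $\cO_{C'}$. Specialization gives a $\kappa'$-point of $Z$. Let $\eta$ be its image, with residue field $K\subset\kappa'$. Let $\cV$ be the intersection of $K$ with the image of $C'^+$. Choose a chart as in Lemma \ref{charts}. Choose a separating transcendence basis $x_1,\dots,x_r\in E$ for the fraction field $K_0$ of $E$.

\emph{Step 1: a lift over $T_0$.} At every test point $\spe(\xi)$ lies at $\eta$. Since $T$ splits its open covers, it is a finite disjoint union of pieces on each of which $\spe(\xi)$ lands in an affine open subset of $Z$. Functions vanishing at $\eta$ pull back to $0$ in $\cG(T)/\fm$, and the other functions pull back to units. So we get a homomorphism $K\to\cG(T)/\fm$. It is determined by its values at the test points, and is therefore compatible with $p_1$ and $p_2$.

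Lift the images of the $x_j$ to $\tilde x_j\in\cG(T_0)$. Then $\varepsilon=p_2^*\tilde x-p_1^*\tilde x$ has coordinates in $\fm$. As $K_0$ is separable over $k(x)$, there is a unique lift $z_0:K_0\to\cG(T_0)$ with $z_0(x_j)=\tilde x_j$. For $a\in E\subset\cV$ we have $|z_0(a)|\le1$ at every point of $T_y$, of any rank. So $z_0$ maps $E$ to $\cO^+(T_{0,V})$ for small $V$.

The locus where the reduction of $z_0$ agrees with $\spe(\xi)$ is cut out by finitely many functions. They vanish at the test points, and hence lie in $\fm$. Therefore $z_0$ is close to $\xi$ on $T_{0,V}$ for small $V$.

\emph{Step 2: varying the lift.} Taylor expansion is the homomorphism $K_0\to K_0[[w]]$ that reduces to the identity and takes $x_j$ to $x_j+w_j$. It maps $E$ into $E[[w/h]]$ for some non-zero $h\in E$. Indeed, if $a_j$ is a simple root of a polynomial over $k[x]$ whose derivative at $a_j$ is $\Delta_j$, then Newton's method shows that $h=\prod\Delta_j^2$ works. We also write $h$ for the large element $z_0(h)$. Applying $z_0$ to the coefficients gives a homomorphism
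\[
z(w):E\to\cO^+(T_{0,V})[[w/h]].
\]
By the uniqueness of lifts of simple roots, for small $V$ we have
\begin{equation}\label{zinv}
(p_2^*z)(w)=(p_1^*z)(w+\varepsilon).
\end{equation}

On the open perfectoid unit ball over $T_{0,V}$ with coordinates $v=w/h$, the point $z(w)$ is close to $\xi$. Let $F_1,\dots,F_D$ be the coordinates of $t(z(w),\xi)$. They are functions bounded by $1$. So each has an expansion $\sum f_av^a$, with $a\in\mathbf Z[1/p]_{\ge0}^r$ and $f_a\in\cO^\circ(T_{0,V})$.

We claim that the denominators of the exponents are bounded. At any geometric point of rank one, Lemma \ref{estimates}(1) gives $|F_j(v)-F_j(v')|\le|v-v'|^\gamma$. Suppose that the first coordinate of $a$, say, has exact denominator $p^l>1$. In $F_j(v_1+u,v_2,\dots,v_r)-F_j(v)$ the monomial $u^{1/p^l}v^a/v_1^{1/p^l}$ has as its coefficient a non-zero multiple of $f_a$. Take the Gauss norm with $|v|$ fixed, and let $|u|$ tend to $0$. We find that $f_a=0$ if $p^{-l}<\gamma$. This proves the claim.

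Thus $F_j\in\cS_r(T_0)$. These series have constant terms in $\fm$, and they are invariant by \eqref{zinv}.

\emph{Step 3: there are no arcs.} Fix a test point, with completed residue field $C''$. Suppose that all $\bar F_j$ vanish on an arc, whose exponents we may take to be integers. Lift it to a tuple $w(u)$ over $\cO_{C''}$, lifting zero coefficients to zero. If the arc has order $\nu$, then $|w(u)|=|u|^\nu$ for $|u|<1$.

The elements $h$ and $\theta$ have absolute value $1$ at our test point. Lemma \ref{estimates}(2), applied to $z(0)$ and $z(w(u))$, gives
\[
|u|^{\nu\Gamma}\le\max_j\max\bigl(|F_j(0)|,|F_j(w(u))|\bigr).
\]
Every coefficient of $F_j(w(u))$ has absolute value $<1$, and only finitely many of its exponents are at most $\nu\Gamma+1$. So the right side is at most $\max(\rho,|u|^{\nu\Gamma+1})$ for some $\rho<1$ independent of $u$. This is impossible when $|u|$ is near $1$.

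\emph{Step 4: descent.} Lemma \ref{center} now provides $c$ with $p_2^*c+\varepsilon=p_1^*c$. By \eqref{zinv} the two pullbacks of $z(c)$ agree on $T_{1,V}$ for small $V$. Therefore $z(c)$ descends to a homomorphism $z:E\to\cO^+(V)$ which is close to $\xi$. The pair $(z,t(z,\xi))$ is the required map $V\to\cD$.
\end{proof}

\section{The theorem for split groups}\label{sec5}
\subsection{Notation}
Put $\lambda=\mu_1+\dots+\mu_n$ and $d=\lambda(\pi)=d_1\cdots d_n$. Let $P=MN$ be the standard parabolic subgroup such that $M$ is the centralizer of $\lambda$, and let $\bar P=M\bar N$ be its opposite. Each $\mu_i$ is central in $M$. Conjugation by $d$ multiplies each root subgroup of $N$ by a positive power of $\pi$. We define a v-sheaf $Y$ by
\[
Y(S)=\{x:\cY\to G/N \;:\; b\varphi(x)=xd\}.
\]

A point of $\Sht(S)$ is a meromorphic map $g:\cY\dashrightarrow G$ with $b\varphi(g)=g$, of the prescribed type along the divisors above the $\infty_i$. The diamond $\Sht$ is locally spatial, being a $G(F)$-torsor over an open subset of a product of flag varieties. At $\infty_i$ the coset $G(B_{dR}^+)g$ defines a point of $\bar P_i\backslash G$. Let $\Sht^\circ$ be the open subset where, for all $i$, this point lies in the open $N$-orbit.

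\subsection{The open cell}
\begin{lem}\label{cell}
The $G(F)$-translates of $\Sht^\circ$ cover $\Sht$. There is a map $\Sht^\circ\to Y$ which is a torsor under $N(F)$.
\end{lem}
\begin{proof}
The first statement holds because $G(F)$ is Zariski dense in $G$.

For the second, choose functions $\ell_i$ on $\cY_{C^\flat}$ with $\varphi(\ell_i)=\pi\ell_i$ and with divisor $\infty_i$. Put $\ell=\prod\mu_i(\ell_i)$, so that $\varphi(\ell)=\ell d$. A point $g$ lies in $\Sht^\circ$ if and only if it has the form $g=a\ell^{-1}\nu$ locally along each divisor, with $a\in G$ and $\nu\in N$ regular. In that case $x=g\ell N$ is regular, being locally equal to $aN$, and $x\in Y(S)$.

Conversely let $x\in Y(S)$. Its local lifts $a$ to $G$ form an $N$-torsor on $\cY$. The elements $a\ell^{-1}\nu$ form the pushout of this torsor along the regular endomorphism $\nu\mapsto\ell\nu\ell^{-1}$ of $N$. The pushout is stable under $g\mapsto b\varphi(g)$, so it descends to an $N$-torsor on $X_S$. The fiber of $\Sht^\circ$ over $x$ is the sheaf of sections of that torsor. Now $N$ is a successive extension of additive groups, and the pro-\'etale sheaves attached to $H^0(X_S,\cO)$ and $H^1(X_S,\cO)$ are $\underline F$ and $0$ \cite[Proposition II.2.5]{FS}. So the fiber is an $N(F)$-torsor.
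\end{proof}

\subsection{Ordinary chains}
Let $S=\Spa(R,R^+)$. Completing a chain along $\pi=0$ gives a $G$-torsor $\hat\cP_0$ over $W_\oo(R)$, with a Frobenius of type at most $\lambda$. Let $\Ig(S)$ be the set of chains together with a basis of $\hat\cP_0$ in which the Frobenius is $d\varphi$. For such a chain $\cP_0$ and $\cP_n$ are in relative position exactly $\lambda$. So the intermediate lattices are determined by $\cP_0$.

\begin{lem}\label{ordinary}
The map $\Ig\to\Ch$ is an $M(\oo)$-torsor over an open subsheaf.
\end{lem}
\begin{proof}
Consider a chain over $S$. By Mazur's inequality and semicontinuity \cite{RR}, the locus $U\subset\Spec R$ where its isocrystal is in the class of $d$ is open. The $\sigma$-centralizer of $d$ is $M(F)$. So over $U$ the isomorphisms with the constant isocrystal $d$ form a pro-\'etale $M(F)$-torsor \cite[Theorem I.2.1]{FS}.

The lattice $\hat\cP_0$ gives an equivariant map from this torsor to the union of the varieties $X^G_{\lambda'}(d)$ for $\lambda'\le\lambda$. These are empty for $\lambda'\ne\lambda$, by Mazur's inequality. The element $d$ is basic in $M$, with the same image as $\lambda$ in $\pi_1(M)$, and $\lambda$ is positive on the roots in $N$. The Hodge-Newton decomposition \cite[Theorem 1.1(2)]{Kot} therefore gives
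\[
X^G_\lambda(d)=X^M_\lambda(d)=M(F)/M(\oo),
\]
which is discrete. The preimage of the base point is an $M(\oo)$-torsor over $U$. Its pullback to $S$ is the fiber of $\Ig$.
\end{proof}

\begin{lem}\label{igusa}
There is an isomorphism $Y\simeq\Ig$.
\end{lem}
\begin{proof}
We first note that for $j\ge1$ the map
\begin{equation}\label{polar}
1-\pi^j\varphi:B_{[1,q]}/B_{[0,q]}\to B_{[1,1]}/B_{[0,1]}
\end{equation}
is bijective. Both sides contain $W_\oo(R)[1/\pi]/W_\oo(R)$, on which $\pi^j\varphi$ is locally nilpotent. By \eqref{mv} both quotients are $B_{[1,\infty]}/A[1/\pi]=\mathfrak k_\varpi/[\varpi]A[1/\pi]$. The series $\sum_l(\pi^j\varphi)^l$ converges on $\mathfrak k_\varpi$ by \eqref{nilp}, and it preserves $[\varpi]A[1/\pi]$. This proves the assertion.

Now let $x\in Y(S)$. Lift it to $a\in G(B_{[1,q]})$. Then $a^{-1}b\varphi(a)=\nu d$ with $\nu\in N(B_{[1,1]})$. Filter $N$ by the height of roots, and apply \eqref{polar} to the successive quotients. We find that $a$ can be chosen so that $\nu\in N(B_{[0,1]})$, and that it is then unique up to $N(B_{[0,q]})$. By this uniqueness the construction below is independent of $\varpi$.

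The equation $a=b\varphi(a)(\nu d)^{-1}$ extends $a$ to $\cY_{(0,q]}$. The elements $a$ and $a\nu d_1\cdots d_i$ are bases of a chain. There is a unique $\nu_1\in N(W_\oo(R))$ with $\nu_1=\nu\,d\varphi(\nu_1)d^{-1}$, since the right side is a $\pi$-adic contraction. In the basis $a\nu_1$ the Frobenius is $d\varphi$. This defines a map $Y\to\Ig$.

Conversely, consider a point of $\Ig(S)$, with basis $\gamma$ of $\hat\cP_0$. We must show that $\gamma N$ is defined over $A^\dagger$. For $0<\rho<1$ let $A_\rho\subset W_\oo(R)$ be the subring of all $\sum\pi^j[a_j]$ with $|a_j|\le\rho^{-j}$ in the spectral norm. Put $\mathfrak n_\rho=A_\rho\cap\pi W_\oo(R)$. Then $\pi A^\dagger=\bigcup_\rho\mathfrak n_\rho$, the elements of $1+\mathfrak n_\rho$ are units in $A_\rho$, and $A_\rho\subset A_{\rho^q}=\varphi(A_\rho)$.

Since $A^\dagger$ is henselian, $\cP_0$ has a basis over $A^\dagger$ which is congruent to $\gamma$ modulo a high power of $\pi$. In this basis $\gamma\equiv1$ modulo $\pi$, and the Frobenius is $d\,k_0\varphi$ with $k_0\in G(\mathfrak n_\rho)$ for some $\rho$. Thus $\varphi(\gamma)=k_0^{-1}d^{-1}\gamma d$. Write $\gamma=y\nu_1$ with $y\in\bar P$ and $\nu_1\in N$. Then
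\[
\varphi(y)=\Psi(y),
\]
where $\Psi(y)$ is the $\bar P$-component of $k_0^{-1}d^{-1}yd$.

Use coordinates on $\bar P$ that vanish at $1$, coming from $\bar N$ and the big cell of $M$. The map $\Psi$ preserves points with coordinates in $\mathfrak n_\rho$. Its derivative at such points is, modulo $\pi$, the projection $X\mapsto X_M$ to the $M$-coordinates. Suppose inductively that $y\equiv y'+\pi^j[X]$ modulo $\pi^{j+1}$, where $j\ge1$ and $y'$ has coordinates in $\mathfrak n_\rho$. Then
\[
\pi^j[X^q-X_M]\equiv\Psi(y')-\varphi(y')\bmod\pi^{j+1}.
\]
The right side lies in $A_{\rho^q}$. So $|X^q-X_M|\le\rho^{-qj}$, which forces $|X|\le\rho^{-j}$. It follows that $y\in\bar P(A^\dagger)$.

Hence $\gamma N$ is a map $x:\cY_{(0,r]}\to G/N$ with $b\varphi(x)=xd$, for some $r$. This equation extends $x$ to $\cY$, giving a point of $Y(S)$. In the basis $y$ the Frobenius matrix is $\nu_1d\varphi(\nu_1)^{-1}$, which lies in $N(A^\dagger)d$. By the uniqueness of $a$ and $\nu_1$ above, the two constructions are inverse to each other.
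\end{proof}

\subsection{Proof of Theorem \ref{main} for split groups}
\begin{proof}
By Lemma \ref{cell} it is enough to show that each point of $\Sht^\circ$ has a perfectoid open neighborhood. A torsor under a locally profinite group over a perfectoid space is a perfectoid space \cite[Lemma 10.13]{Sch17}. So Lemmas \ref{cell}, \ref{ordinary} and \ref{igusa} show that the composite
\[
\Sht^\circ\to Y\simeq\Ig\to\Ch
\]
is representable in perfectoid spaces.

By Proposition \ref{lifting}, our point has an open neighborhood $V$ on which this map lifts to $V\to\cD$ for some chart. The fiber product $V'=V\times_{\Ch}\cD$ is a perfectoid space, and the lift is a section of the projection $V'\to V$. Thus $V$ is the equalizer of the identity of $V'$ and the composite $V'\to V\to V'$. Since perfectoid spaces admit fiber products, $V$ is a perfectoid space.
\end{proof}

\section{Arbitrary groups}\label{sec6}
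\subsection{Proof of Theorem \ref{main}}
\begin{proof}
Now let $G$ be any connected reductive group over $F$. Choose a finite Galois extension $F'$ of $F$ that splits $G$. The Fargues-Fontaine curve for $F'$ is $X_S\otimes_FF'$. Each $\infty_i$ has $[F':F]$ preimages on it, with the same completed local ring as $\infty_i$. The total number of these points is
\[
n[F':F]\le[F':\mathbf Q_p].
\]
The bundle $\cE_b$ pulls back to a bundle $\cE_{b'}$ for the split group $G_{F'}$. Let $\Sht'$ be the space \eqref{sht} for $G_{F'}$, $b'$ and these points, with type $\mu_i$ at each point above $\infty_i$. It is a perfectoid space by \S\ref{sec5}.

The Galois group of $F'/F$ acts on $\Sht'$ over $C^\flat$. By Galois descent its sheaf of fixed points is $\Sht$. This is a finite limit of perfectoid spaces over $C^\flat$, and hence a perfectoid space. For $\mathcal M_\infty$, untilting gives a perfectoid space over $C$.
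\end{proof}

\subsection{Proof of Corollary \ref{vanishing}}
\begin{proof}
The sheaves $\cO^+$ and $\cO^+/p$ are almost acyclic for the v-topology on affinoid perfectoid spaces \cite[Proposition 8.8]{Sch17}. By Theorem \ref{main}, their v-cohomology on $U$ is therefore almost the cohomology of a sheaf on the spectral space $|U|$. Since $U$ is pro-\'etale over $\mathcal M_K$, this space has Krull dimension at most $\dim\mathcal M_K$. Its cohomological dimension obeys the same bound \cite{Sche}.
\end{proof}

\subsection{Remarks concerning the scope of the theorem}
The bound $n\le[F:\mathbf Q_p]$ is the one under which the space of sections of $\cO(n)$ is known to be a perfectoid ball \cite[Proposition II.2.5]{FS}. Theorem \ref{main} may be regarded as a non-linear form of that fact.

Two questions are not settled here. In the cases treated in \cite{SW13}, the functions of finite level are also known to be locally dense in the functions on $\mathcal M_\infty$. We have proved only that the limit of the tower is representable. Also, our argument uses the affine Deligne-Lusztig variety as a substitute for the special fiber of an integral model, so it does not apply as it stands to global Shimura varieties.

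\begin{thebibliography}{SW20}
\bibitem[Ans]{Ans} J.~Ansch\"utz, \emph{Extending torsors on the punctured $\mathrm{Spec}(A_{\mathrm{inf}})$}, J. Reine Angew. Math. \textbf{783} (2022).
\bibitem[BP]{BP} O.~B\"ultel and G.~Pappas, \emph{$(G,\mu)$-displays and Rapoport-Zink spaces}, J. Inst. Math. Jussieu \textbf{19} (2020).
\bibitem[BS]{BS} B.~Bhatt and P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. \textbf{209} (2017).
\bibitem[FS]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[GIZ]{GIZ} I.~Gleason, A.~Ivanov and F.~Zillinger, \emph{Meromorphic vector bundles on the Fargues-Fontaine curve}, arXiv:2307.00887.
\bibitem[Gle]{Gle} I.~Gleason, \emph{On the geometric connected components of moduli spaces of $p$-adic shtukas and local Shimura varieties}, preprint, 2021.
\bibitem[He]{He} T.~He, \emph{Perfectoidness via Sen theory and applications to Shimura varieties}, preprint, 2024.
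\bibitem[HJ]{HJ} D.~Hansen and C.~Johansson, \emph{Perfectoid Shimura varieties and the Calegari-Emerton conjectures}, J. London Math. Soc. \textbf{108} (2023).
\bibitem[HV]{HV} U.~Hartl and E.~Viehmann, \emph{The Newton stratification on deformations of local $G$-shtukas}, J. Reine Angew. Math. \textbf{656} (2011).
\bibitem[Ito]{Ito} K.~Ito, \emph{Deformation theory for prismatic $G$-displays}, preprint, 2023.
\bibitem[Ked]{Ked} K.~Kedlaya, \emph{Some ring-theoretic properties of $\mathbf A_{\mathrm{inf}}$}, in: $p$-adic Hodge theory, Simons Symposia, Springer, 2020.
\bibitem[KL]{KL} K.~Kedlaya and R.~Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque \textbf{371} (2015).
\bibitem[Kot]{Kot} R.~Kottwitz, \emph{On the Hodge-Newton decomposition for split groups}, Int. Math. Res. Not. (2003), no.~26.
\bibitem[RR]{RR} M.~Rapoport and M.~Richartz, \emph{On the classification and specialization of $F$-isocrystals with additional structure}, Compositio Math. \textbf{103} (1996).
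\bibitem[RV]{RV} M.~Rapoport and E.~Viehmann, \emph{Towards a theory of local Shimura varieties}, M\"unster J. Math. \textbf{7} (2014).
\bibitem[Sche]{Sche} C.~Scheiderer, \emph{Quasi-augmented simplicial spaces, with an application to cohomological dimension}, J. Pure Appl. Algebra \textbf{81} (1992).
\bibitem[Sch15]{Sch15} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. \textbf{182} (2015).
\bibitem[Sch17]{Sch17} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem[Shen]{Shen} X.~Shen, \emph{On some generalized Rapoport-Zink spaces}, Canad. J. Math. \textbf{72} (2020).
\bibitem[SW13]{SW13} P.~Scholze and J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. \textbf{1} (2013).
\bibitem[SW20]{SW20} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. \textbf{207}, Princeton Univ. Press, 2020.
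\bibitem[Wei]{Wei} J.~Weinstein, \emph{Semistable models for modular curves of arbitrary level}, Invent. Math. \textbf{205} (2016).
\bibitem[Zhu]{Zhu} X.~Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. \textbf{185} (2017).
\end{thebibliography}

\end{document}
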